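\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathsf T}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal Strichartz estimates inside strictly convex domains]{Optimal Strichartz estimates for the Schr\"odinger equation inside strictly convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the semiclassical Schr\"odinger equation with Dirichlet condition on a compact manifold of dimension $d$ with smooth strictly convex boundary. For $d\ge3$ we determine all the scale invariant Strichartz estimates: they hold exactly when $\frac1q\le(\frac d2-\frac16)(\frac12-\frac1r)$, endpoint included. This replaces the loss of $1/4$ given by the sharp dispersion estimate of Ivanovici and Planchon by the conjectured loss of $1/6$. For $d=2$ we obtain the optimal range when $r\le8$, and a loss of at most $3/14$ for all $r<\infty$.
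\end{abstract}
\maketitle

\section{Introduction}
Let $(\Omega,g)$ be a smooth compact Riemannian manifold of dimension $d\ge2$ whose boundary has positive definite second fundamental form. We study
\begin{equation}\label{SE}
(ih\partial_t-h^2\Delta_g)v_h=0\ \text{ in }\Omega,\qquad v_h|_{t=0}=v_{h,0},\qquad v_h|_{\partial\Omega}=0 .
\end{equation}
Fix a nonzero $\psi\in C_0^\infty((0,\infty))$. For $2\le q,r\le\infty$ we write $\delta=\frac12-\frac1r$, and we ask whether
\begin{equation}\label{Str}
\|\psi(-h^2\Delta_g)v_h\|_{L^q([-1,1];L^r(\Omega))}\le C\,h^{-d\delta+1/q}\|v_{h,0}\|_{L^2(\Omega)}
\end{equation}
holds uniformly in $h\in(0,1]$ and $v_{h,0}$. Without boundary it does for $\frac1q\le\frac d2\delta$, $r<\infty$, by \cite{BGT,KT}. If it holds for $\frac1q\le\beta\delta$, one speaks of a loss of $\frac d2-\beta$.

For an arbitrary boundary, a restricted range was obtained in \cite{BSS} by summing over short time intervals, following \cite{SS}. For a strictly convex boundary, the best result so far is a loss of $1/4$. It is due to Ivanovici \cite{Iv23} in the Friedlander model and to Ivanovici and Planchon \cite[Theorems 1.1 and 1.2]{IP} in general. It comes from a dispersion estimate whose exponent cannot be improved, because of swallowtail caustics. On the other hand, gallery modes force a loss of at least $1/6$ in the model \cite{Iv10a}.

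A loss of $1/6$ is conjectured in \cite[Introduction]{IP}, and one of $1/6+\epsilon$ in \cite[Conjecture 1]{Iv25}. These papers approach it through pointwise bounds for exponential sums over the zeros of the Airy function. This gives $\frac16+\frac5{114}$ for a one-dimensional model \cite{Iv25}, and reaching $1/6$ in that way needs bounds which are not known. Our first result settles the question for $d\ge3$ without such bounds.

\begin{thm}\label{thm1}
Let $d\ge3$ and $2\le q,r\le\infty$. Then \eqref{Str} holds if and only if
\begin{equation}\label{range}
\frac1q\le\Big(\frac d2-\frac16\Big)\Big(\frac12-\frac1r\Big).
\end{equation}
\end{thm}

\begin{thm}\label{thm2}
Let $d=2$. Condition \eqref{range} is necessary for \eqref{Str}, and it is sufficient if $r\le8$. Moreover, \eqref{Str} holds if $r<\infty$ and $\frac1q\le\frac{11}{14}\big(\frac12-\frac1r\big)$, and if $r=\infty$ and $q>\frac{28}{11}$.
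\end{thm}

\begin{rmq}
The endpoint is $(q,r)=(2,\frac{2(3d-1)}{3d-7})$. For $d=3$ it is $(2,8)$, to be compared with $(2,10)$ in \cite{IP}. Summing over time intervals and frequencies as in \cite[Section 5]{IP}, we get in physical time
\[
\|e^{-it\Delta_g}v_0\|_{L^2([0,1];L^8(\Omega))}\le C\|(1-\Delta_g)^{5/16}v_0\|_{L^2(\Omega)} .
\]
\end{rmq}

\begin{rmq}
For $d=2$ and $r>8$ we do not reach \eqref{range}, and the optimal range remains open. At $r=\infty$, the conjecture asks for $q\ge12/5$, we obtain $q>28/11$, and \cite{IP} gives $q\ge8/3$.
\end{rmq}

Let us describe the proof. Waves meeting the boundary at an angle $\sqrt\gamma$ involve $\lambda=\gamma^{3/2}/h$ gallery modes, and are reflected $T=\tau/\sqrt\gamma$ times during a time $\tau$. The two regimes $T\le\lambda^{1/3}$ and $T\ge\lambda^{1/3}$ are treated differently.
\begin{itemize}
\item In Section \ref{s2} we expand any solution, near a gliding point, in Melrose--Taylor quasimodes with square summable coefficients. Such expansions were built for Dirac data in \cite{ILLP,IP}. We obtain ours from the normal derivative on the boundary.
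\item In Section \ref{s3} we deal with $T\le\lambda^{1/3}$. The pointwise bounds are variants of those in \cite{ILP,ILLP,Iv23,IP}, which we prove again for our amplitudes. We combine them with estimates between two reflections, as \cite{ILLP} does for waves, and with the fact that a ray spends little time near its turning points. The exponent $11/14$ comes from the third derivative test, whose use in this context is due to \cite{Iv25}.
\item Section \ref{s4} contains the main idea. For $T\ge\lambda^{1/3}$ we build tangential wave packets which follow the same tube for all the modes. Tangential dispersion then acts across tubes, while normal dispersion is only used inside a tube and for less than one period of reflection. Splitting a Gram matrix into near and far parts, as we do there, is familiar from large value estimates \cite{Mo} and from restriction theory \cite{Bo}.
\item In Section \ref{s5} we sum the pieces and prove that \eqref{range} is necessary.
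\end{itemize}

Throughout, $n=d-1$, $\langle z\rangle=(1+|z|^2)^{1/2}$, $M$ is an arbitrarily large integer, and $\chi$ denotes various smooth cutoffs. Constants in $\lesssim$ and $\sim$ do not depend on $h,\gamma,\tau$ or on the data. We write $O_{C^\infty}$ for a bound which also holds for all derivatives.

\section{A parametrix construction}\label{s2}

\subsection{The Melrose--Taylor quasimodes}
Near a boundary point we use geodesic normal coordinates $(x,y)\in\R\times\R^n$, with $\Omega=\{x>0\}$, and we extend the metric to a closed manifold containing this chart. After conjugation by a smooth positive factor, $P=-h^2\Delta_g$ is the sum of $h^2D_x^2$ and of a tangential operator with principal symbol $R(x,y,\eta)$. We may assume $R(0,0,\eta)=|\eta|^2$. By convexity, $R_1(\eta)=\partial_xR(0,0,\eta)$ is positive definite. Set
\[
\LL=hD_t-P,\qquad E(\theta,\alpha)=|\theta|^2+\alpha R_1(\theta)^{2/3}.
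\]
The functions $\A_0(\omega)=Ai(-\omega)$ and $\A_+(\omega)=Ai(e^{-i\pi/3}\omega)$ solve $\A''=-\omega\A$, and $\A_+$ has no real zero. The zeros $\omega_k$ of $\A_0$ are given by $L(\omega_k)=2\pi k$, where $L$ is smooth and increasing,
\[
L(\omega)=\tfrac43\omega^{3/2}+\tfrac\pi2+O(\omega^{-3/2})
\]
with symbol bounds, and $L'(\omega_k)=2\pi\A_0'(\omega_k)^2$ (see \cite[Section 2]{IP}). We put $\alpha_k=h^{2/3}\omega_k$, so that $\alpha_{k+1}-\alpha_k\sim h/\sqrt{\alpha_k}$.

The next result is from \cite[Chapter 4]{MT}. The normalization (i) is that of \cite[Section 2 and Appendix]{ILLP}, recalled in \cite[Section 2]{IP}.

\begin{thm}[Melrose--Taylor]\label{MT}
Let $\theta_0\ne0$. Near $(x,y,\theta,\alpha)=(0,0,\theta_0,0)$ there are smooth real functions $\phi,\zeta$ and symbols $p_0,p_1$, bounded in $C^\infty$ uniformly in $h$, with $p_0$ elliptic, such that:
\begin{enumerate}
\item[(i)] $\zeta=\alpha-xe_0$ with $e_0>0$; at $(x,y)=(0,0)$ one has $\phi=0$ and $\nabla_y\phi=\theta+O(\alpha^2)$.
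\item[(ii)] With $\langle\cdot,\cdot\rangle$ the polarization of $\xi^2+R$, the equations $\langle d\phi,d\phi\rangle+\zeta\langle d\zeta,d\zeta\rangle=E$ and $\langle d\phi,d\zeta\rangle=0$ hold for $\zeta\ge0$, and to infinite order at $x=0$.
\item[(iii)] If $\A''=-\omega\A$ and $G_\A=e^{i\phi/h}(p_0\A+h^{1/3}xp_1\A')(h^{-2/3}\zeta)$, then
\[
(P-E)G_\A=e^{i\phi/h}(\mathsf r_0\A+\mathsf r_1\A')(h^{-2/3}\zeta),\qquad \mathsf r_j=O_{C^\infty}\big(h^M+\min(|x|,\zeta_-)^M\big).
\]
\end{enumerate}
\end{thm}

By (ii), $\phi=\phi|_{x=0}+O(x^2)$. We work where $|y|\le\eps$, $|\theta-\theta_0|\le\eps$ and $|\alpha|\lesssim\gamma_0$, with $\gamma_0\ll\eps\ll1$. Cutting off $\phi|_{x=0}-y\cdot\theta$ outside $|y|\le2\eps$, we may assume that $\Phi_0=tE+\phi|_{x=0}$ is defined for all $y\in\R^n$ and that
\begin{equation}\label{flat}
\partial_\theta^j(\nabla_y\Phi_0-\theta)=O(\eps)\quad(|j|\le2),\qquad \partial_\alpha\nabla_y\Phi_0=O(\eps).
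\end{equation}

\subsection{Expansion in gallery modes}
Let $f=(f_k)\in\ell^2(L^2(\R^n))$ be supported in $|\theta-\theta_0|\le\eps/2$, $\alpha_k\le\gamma_0$. We define
\[
\G f(t,x,y)=h^{-n/2}\sum_k\int e^{itE(\theta,\alpha_k)/h}\,\frac{G_{\A_0}(x,y,\theta,\alpha_k)}{h^{1/3}\A_0'(\omega_k)}\,f_k(\theta)\,d\theta .
\]
Then $\G f|_{x=0}=0$ and $\LL\G f=O(h^\infty)\|f\|$ for $x\ge0$.

A \emph{tangential cutoff} is a semiclassical pseudodifferential operator in $(t,y)$ whose symbol depends smoothly on $x$ and is compactly supported. Such operators are uniformly bounded on $L^q_tL^r_{x,y}$. Let $\kappa_0=(0,0;|\theta_0|^2,\theta_0)\in T^*(\R_t\times\R^n_y)$ be the gliding point.

\begin{prop}\label{rep}
Let $v=\psi(P)v_h$ with $\|v_{h,0}\|_{L^2}=1$. If the tangential cutoff $Q$ is supported close enough to $\{x=0\}\times\{\kappa_0\}$, there exists $f$ with $\|f\|\lesssim1$ and $Qv=Q\G f+O(h^\infty)$ in $L^\infty(x\ge0)$.
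\end{prop}

\begin{lemma}\label{prop}
Fix a small $c_1>0$. Let $D$ and $F$ be bounded in $L^2$ by a power of $h^{-1}$, with $\LL D=F\otimes\delta_{x=0}+O_{L^2}(h^\infty)$ in the chart and $\kappa_0\notin WF_h(F)$. Assume that, for one choice of sign, $WF_h(D)$ does not meet $\{x=-c_1,\ \pm\xi>0\}$. Then $QD=O(h^\infty)$ in $L^\infty$ for $Q$ as above.
\end{lemma}
\begin{proof}
Along bicharacteristics, $\ddot x=-2\partial_xR<0$. The one issued from $x=\xi=0$ over $\kappa_0$ therefore stays in $x<0$, and reaches $x=-c_1$ once with each sign of $\xi$. Along it $\LL D$ is microlocally $O(h^\infty)$, hence so is $D$, by propagation of singularities \cite[Appendix E]{DZ}. At the other points over $\{x=0\}\times\{\kappa_0\}$, including $|\xi|=\infty$, the operator $\LL$ is elliptic. Thus $QD=O(h^\infty)$ in $H^1$. Its tangential frequencies are $O(1/h)$, so the $L^\infty$ bound follows.
\end{proof}

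\begin{proof}[Proof of Proposition \ref{rep}]
Let $\mathsf v=h\partial_xv|_{x=0}$. Rellich's identity, obtained by pairing the equation with $\chi(x)hD_xv$, gives $\|\mathsf v\|_{L^2(|t|\le1)}\lesssim1$.

For a function $\mathsf w(Y,\varrho)$ on $\R^n\times\R$, let $\hat{\mathsf w}(\theta,\alpha)=\int e^{-i(Y\cdot\theta+\varrho\alpha)/h}\mathsf w\,dYd\varrho$ and
\[
\mathcal N\mathsf w(t,y)=\frac{h^{-d}}{2\pi}\iint e^{i\Phi_0/h}\,(hp_1-e_0p_0)|_{x=0}\,\chi(\theta,\alpha)\,\hat{\mathsf w}\,d\theta d\alpha .
\]
Here $\chi=1$ on the supports of the Fourier transforms used below. By \eqref{flat} and $\partial_\alpha E>0$, $\mathcal N$ is an elliptic Fourier integral operator whose canonical transformation sends $\kappa_1=(0,0;\theta_0,0)$ to $\kappa_0$. Choose $\mathsf w$, microlocalized near $\kappa_1$, with $\|\mathsf w\|_{L^2}\lesssim1$ and $\mathcal N\mathsf w=\mathsf v$ microlocally near $\kappa_0$.

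\emph{Step 1: the Dirichlet condition.} Let $\omega=h^{-2/3}\alpha$, and let $\mathcal W=\A_0'\A_+-\A_0\A_+'$, a nonzero constant. Consider the single layer potential
\[
W=\frac{h^{-d-1/3}}{2\pi\mathcal W}\iint e^{itE/h}\big\{1_{x>0}\,G_{\A_0}\,\A_+(\omega)+1_{x<0}\,G_{\A_+}\,\A_0(\omega)\big\}\hat{\mathsf w}\,d\theta d\alpha .
\]
The products of Airy functions which appear here are $O(h^{-C}\exp(-c\min(|x|,\zeta_-)^{3/2}/h))$. By (iii), $\LL W=O(h^\infty)$ on each side of $x=0$. Moreover $W$ is continuous across $x=0$, and the jump of $h\partial_xW$ is $\mathcal N\mathsf w$.

Near $x=-c_1$ we have $\zeta\sim c_1$, so the phase of $G_{\A_+}$ is $\phi+\frac23\zeta^{3/2}$, whose $x$ derivative is negative. Lemma \ref{prop} thus applies to $1_{x>0}v-W$. Since $v|_{x=0}=0$, we get $\kappa_0\notin WF_h(W|_{x=0})$.

This trace is an elliptic Fourier integral operator with phase $\Phi_0$ applied to $h^{-1/3}(\A_0\A_+)(h^{1/3}D_\varrho)\mathsf w$. Let $\mathsf w_1=b(Y,hD_Y)\chi(hD_\varrho)\mathsf w$, with cutoffs of small support which equal one near $\kappa_1$. They commute with functions of $D_\varrho$, so for some $c>0$,
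\begin{equation}\label{dir}
(\A_0\A_+)(h^{1/3}D_\varrho)\mathsf w_1=O(h^\infty)\quad\text{in } H^M(\{|\varrho|\le c\}).
\end{equation}

\emph{Step 2: the modes.} For $x\ge0$, the function
\[
U=h^{-1/3}\A_0(h^{1/3}D_\varrho-h^{-2/3}x)\,\A_+(h^{1/3}D_\varrho)\mathsf w_1
\]
solves $hD_\varrho U=HU$, where $H=h^2D_x^2+x$. Its boundary value is $O(h^\infty)$ for $|\varrho|\le c$. Subtract a lift of this boundary value and apply the energy estimate to the result and to its $\varrho$ derivative. This shows that, for $|\varrho|\le c$, $U$ is $O(h^\infty)$-close in $H^2_x$ to an exact solution of the Dirichlet problem for $H$. The Dirichlet eigenvalues of $H$ are the $\alpha_k$.

Now
\[
-h\partial_xU|_{x=0}=\mathcal W\mathsf w_1+\big((\A_+'/\A_+)\A_0\A_+\big)(h^{1/3}D_\varrho)\mathsf w_1 .
\]
Since $\A_+'/\A_+$ is a symbol of order $1/2$ on $\R$, the corresponding multiplier is pseudolocal, and by \eqref{dir} the last term is $O(h^\infty)$ for $|\varrho|\le c/2$. On this interval we therefore have
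\[
\mathsf w_1=\sum_k\mathsf g_k(Y)e^{i\varrho\alpha_k/h}+O(h^\infty).
\]
Apply to both sides a multiplier $\chi(hD_Y,hD_\varrho)$ equal to one near $(\theta_0,0)$, and call $\mathsf w_2$ the resulting sum, with coefficients still denoted by $\mathsf g_k$. If the support of this multiplier is small, the remaining frequencies $\alpha_k/h$ have gaps larger than $8\pi/c$. Ingham's inequality \cite{In} on $|\varrho|\le c/4$ then gives $\sum\|\mathsf g_k\|^2_{L^2}\lesssim1$.

\emph{Step 3: conclusion.} Put $f_k=h^{-n/2}\hat{\mathsf g}_k$. Then $\|f\|\lesssim1$ and $h\partial_x\G f|_{x=0}=\mathcal N\mathsf w_2$. As $\mathsf w_2=\mathsf w$ microlocally near $\kappa_1$, this trace equals $\mathsf v$ microlocally near $\kappa_0$. We conclude by applying Lemma \ref{prop} to $1_{x>0}(v-\G f)$.
\end{proof}

\subsection{Localization depending on the angle of incidence}
For $h^{2/3}\lesssim\gamma\lesssim\gamma_0$, set $\lambda=\gamma^{3/2}/h$, $x=\gamma X$, $\alpha=\gamma A$, $Z=(t,x,y)$, and
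\[
\Phi(Z,\theta,\alpha,\sigma)=tE+\phi+\gamma^{3/2}\sigma^3/3-\gamma^{1/2}\sigma\zeta .
\]
An \emph{amplitude} is a function $a(X,y,\theta,A,\sigma)$, uniformly bounded in $C^\infty$, which is supported where $|X|\le C$, $|y|\le\eps$, $|\theta-\theta_0|\le\eps$, $\frac12\le A\le2$, and where $\sigma$ lies in a subinterval of $[-C,C]$ of length $1/10$. For $|t|\le\frac12$ and $x$ of either sign, let
\[
\G_af(Z)=h^{-n/2}\gamma^{-1/2}\lambda^{1/2}\sum_k\iint e^{i\Phi(Z,\theta,\alpha_k,\sigma)/h}\,a(X,y,\theta,\alpha_k/\gamma,\sigma)\,f_k(\theta)\,d\theta d\sigma .
\]
Sections \ref{s3} and \ref{s4} are devoted to the following estimate.

\begin{prop}\label{main}
Let $\lambda$ be large. Then $\|\G_af\|_{L^qL^r}\lesssim h^{-d\delta+1/q}\|f\|$ in each of these cases:
\[
\text{\rm(a) } d\ge3,\ q=2,\ \delta=\tfrac3{3d-1};\qquad
\text{\rm(b) } d=2,\ (q,r)=(\tfrac{16}5,8);\qquad
\text{\rm(c) } d=2,\ \tfrac1q=\tfrac{11}{14}\delta,\ 2<r<\infty .
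\]
\end{prop}

On the closed manifold, \cite[Proposition 2.9]{BGT}, Duhamel's formula and Sobolev embedding give, for $|I|\le1$, $q\ge2$, $r<\infty$ and $\frac1q\le\frac d2\delta$,
\begin{equation}\label{free}
\|u\|_{L^q(I;L^r)}\lesssim h^{-d\delta+1/q}\big(|I|^{-1/2}\|u\|_{L^2(I;H^d_h)}+h^{-1}|I|^{1/2}\|\LL u\|_{L^2(I;H^d_h)}\big),
\end{equation}
where $H^d_h$ is the semiclassical Sobolev space.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] If $|I|\ge\sqrt\gamma$ and $0<\mu\lesssim1$, then $\|\G_{a\chi(\sigma/\mu)}f\|^2_{L^2(I\times\R^d)}\lesssim\mu|I|\,\|f\|^2$.
\item[(ii)] $\|\G_af(t)\|_{L^2}\lesssim\|f\|$ for all $t$.
\item[(iii)] If $|I|=\sqrt\gamma$ and $(q,r)$ is as in \eqref{free}, then $\|\G_af\|_{L^q(I;L^r)}\lesssim h^{-d\delta+1/q}\|f\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) we may take $|I|=\sqrt\gamma$. A Fourier series reduces us to $a=a_1(X,y)a_2(\theta,A,\sigma)$. In the variable $s=\sqrt\gamma\sigma$, the phase $\Phi=tE+\phi+s^3/3-s\zeta$ does not depend on $\gamma$, and
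\[
\G_{a\chi(\sigma/\mu)}f=a_1\,h^{-d/2}\sum_k\iint e^{i\Phi/h}F_k(\theta,s)\,d\theta ds,\qquad\sum\|F_k\|^2_{L^2}\lesssim\mu\|f\|^2 .
\]
We majorize $1_I|a_1|^2$ by $C\chi_1((t-t_0)/\sqrt\gamma)\chi(x,y)$, where $\hat\chi_1$ has small support and $\chi$ is supported in $|x|+|y|\lesssim\eps$, and we expand the square.

The $t$ integral vanishes unless $|E-E'|\le ch/\sqrt\gamma$. If $k\ne k'$, this forces $|\theta-\theta'|\gtrsim|\alpha_k-\alpha_{k'}|$. The Jacobian matrix of $\nabla_{x,y}\Phi$ in $(s,\theta)$ is $\mathrm{diag}(e_0,\mathrm{Id})+O(\eps)$, and $\partial_\alpha\nabla_{x,y}\Phi=O(\eps)$. So in all cases
\[
|\nabla_{x,y}(\Phi-\Phi')|\gtrsim\mathsf d:=|\theta-\theta'|+|s-s'|+|\alpha_k-\alpha_{k'}| .
\]
Integrations by parts bound the kernel by $h^{-d}\sqrt\gamma\langle\mathsf d/h\rangle^{-M}$. The $\alpha_k$ being $h$-separated, Schur's test gives (i).

By Theorem \ref{MT}(ii), $\partial_t\Phi-\langle d\Phi,d\Phi\rangle$ equals $(\zeta-s^2)\langle d\zeta,d\zeta\rangle$ plus a smooth function vanishing for $\zeta\ge0$. It is thus a smooth multiple of $\zeta-s^2=-\gamma^{-1/2}\partial_\sigma\Phi$. Integrating by parts in $\sigma$, and using $\partial_x\Phi=O(\sqrt\gamma)$ for the transport terms, we find
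\[
\LL\G_a=h\gamma^{-1/2}\G_{a'}
\]
for another amplitude $a'$. Semiclassical derivatives of $\G_a$ are also of the form $\G_{a'}$. Now (i) with $\mu\sim1$ and the energy inequality on an interval of length $\sqrt\gamma$ give (ii), and \eqref{free} gives (iii).
\end{proof}

\subsection{Reduction to separated time intervals}\label{red}
We must bound $K=\G_a\G_a^*$ from $L^{q'}L^{r'}$ to $L^qL^r$. Let $T_0$ be a large constant. A Whitney decomposition splits $[-\frac12,\frac12]^2$ into squares of side $\sim T_0\sqrt\gamma$ along the diagonal, and squares $I\times J$ of dyadic side $\tau\in[T_0\sqrt\gamma,1]$ with $\mathrm{dist}(I,J)\sim\tau$. At each scale, an interval belongs to a bounded number of squares. Since $q\ge2$, it is enough to estimate one square at each scale and to sum over the scales. The diagonal squares are handled by Lemma \ref{basic}(iii).

From now on we fix $I,J$ and write $K$ for $1_IK1_J$. We set $T=\tau/\sqrt\gamma\ge T_0$, so that
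\[
\gamma\le T^{-2},\qquad \lambda\le\tau/h,\qquad \lambda T^3=\tau^3/h .
\]
We say that an operator has \emph{size $V$ at $(q,r)$} if its norm from $L^{q'}L^{r'}$ to $L^qL^r$ is
\[
\lesssim\tau^{2/q}\big((h\tau)^{-n/2}\gamma^{-1}V\big)^{2\delta}.
\]
We shall use the following facts.
\begin{itemize}
\item Under complex interpolation, $\delta\log V$ is interpolated linearly. By H\"older's inequality, a size at $(q,r)$ is also a size at $(q_1,r)$ for $q_1\le q$.
\item By Lemma \ref{basic}(ii), $K$ has any size at $(q,2)$.
\item If the kernel is $(h\tau)^{-n/2}\gamma^{-1}S$ with $|S|\lesssim V$, the size at $(q,\infty)$ is $V$.
\item If $\frac1q=\frac d2\delta$ and $r<\infty$, summing Lemma \ref{basic}(iii) over $T$ intervals bounds $K$ by $(T/h)^{2/q}$. So $K$ has size $T^{n/2}\lambda^{1/2}$ at such pairs.
\end{itemize}
Proposition \ref{main} follows once we show that
\begin{equation}\label{goal}
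K\text{ has size }\lambda^{2/3}\text{ in cases (a) and (b), and size }\lambda^{5/7}T^{1/7}\text{ in case (c)}.
\end{equation}
Indeed $\gamma^{-1}\lambda^{2/3}=h^{-2/3}$ and $\lambda^{5/7}T^{1/7}=\lambda^{2/3}(\tau^3/h)^{1/21}$. The resulting norms are $\tau^{2\delta/3}h^{-2d\delta+2/q}$ and $\tau^{6\delta/7}h^{-2d\delta+2/q}$, which are summable in $\tau$.

\section{Dispersion estimates}\label{s3}

\subsection{The sum over reflections}
Write the kernel of $K$ as $(h\tau)^{-n/2}\gamma^{-1}S(Z,Z')$. Let $\mu_0=C_0\max(T^{-1},\lambda^{-1/3})$ with $C_0$ large. Define $K^{\rm turn}$ and $S^{\rm turn}$ by replacing $a$ with $a\chi(\sigma/\mu_0)$, where $\chi=1$ near $0$. This selects the rays which are close to a turning point at both ends.

\begin{prop}\label{point}
If $T\le\lambda^{1/3}$, then $|S^{\rm turn}|\lesssim\lambda^{3/4}T^{-1/4}$ and $|S-S^{\rm turn}|\lesssim\lambda^{2/3}$. If $\lambda^{1/3}\le T\le\lambda$, then $|S|\lesssim(\lambda T)^{1/2}$.
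\end{prop}

\begin{proof}
We may assume $t>t'$.

\emph{Step 1: the tangential variables.} By \eqref{flat} and integrations by parts in $\theta$,
\begin{equation}\label{far}
|S|+|S^{\rm turn}|\lesssim(h/|y-y'|)^M\qquad\text{if }|y-y'|\ge C\tau .
\end{equation}
Otherwise, the part of the phase which depends on $\theta$ is $\tau$ times
\[
\tau^{-1}\{(t-t')E+\phi(x,y,\cdot)-\phi(x',y',\cdot)\}+s_1e_0(x,y,\cdot)-s_2e_0(x',y',\cdot),\qquad s_1=\tfrac{\gamma X\sigma}T,\quad s_2=\tfrac{\gamma X'\sigma'}T .
\]
This function is bounded in $C^\infty$. Its Hessian in $\theta$ is $2\frac{t-t'}\tau\mathrm{Id}+O(\eps)$, and its $\alpha$ derivative is positive and $\sim1$. If it has no critical point near the support, then $S$ and $S^{\rm turn}$ are $O(1)$. Otherwise let $F_0(\alpha,s_1,s_2)$ be its critical value. With $A_k=\alpha_k/\gamma$, stationary phase gives
\begin{equation}\label{Ssum}
S=\lambda\sum_k\iint e^{i\lambda[\sigma^3/3-\sigma'^3/3-A_k(\sigma-\sigma')+F(A_k,\sigma,\sigma')]}\,b(A_k,\sigma,\sigma')\,d\sigma d\sigma',
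\end{equation}
where $b$ is bounded in $C^\infty$ and
\[
F=\frac T\gamma F_0\Big(\gamma A,\frac{\gamma X\sigma}T,\frac{\gamma X'\sigma'}T\Big).
\]
For $S^{\rm turn}$ one inserts $\chi(\sigma/\mu_0)\chi(\sigma'/\mu_0)$. The functions
\begin{equation}\label{ell}
\ell(A)=A-\partial_\sigma F(A,0,0),\qquad\tilde\ell(A)=A+\partial_{\sigma'}F(A,0,0)
\end{equation}
have derivative $1+O_{C^\infty}(\gamma)$.

\emph{Step 2: Poisson summation.} We use
\begin{equation}\label{Poisson}
\sum_k\mathsf F(\omega_k)=\frac1{2\pi}\sum_{N\in\mathbb Z}\int e^{-iNL(\omega)}L'(\omega)\mathsf F(\omega)\,d\omega,\qquad\omega=\lambda^{2/3}A .
\end{equation}
Since $\partial_AF\sim T\ge T_0$, the terms with $N\not\sim T$ are nonstationary in $A$ and sum to $O(1)$. For $N\sim T\le\lambda$, the factor $e^{-iN(L-\frac43\lambda A^{3/2})}$ goes into the amplitude.

Put $(s,s')=(\sigma,\sigma')/N$ and $\Theta=T\partial_\alpha F_0(0)$. Apart from the cubic terms, the phase is $\lambda N$ times
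\[
-\tfrac43A^{3/2}+A(\Theta/N-s+s')+(\text{affine in }s,s')+O_{C^\infty}(\gamma).
\]
Its critical value in $A$ is $\frac1{12}(\Theta/N-s+s')^3+(\text{affine})+O_{C^\infty}(\gamma)$. Let $A_N^*\sim1$ be the critical point for $s=s'=0$. Stationary phase in $A$ gives
\[
S=\lambda^{3/2}T^{-1/2}\sum_{N\sim T}I_N+O(1),\qquad
I_N=\iint e^{i\lambda(\sigma^3/3-\sigma'^3/3-\ell_N\sigma+\tilde\ell_N\sigma'+Q_N)}\,b_N\,d\sigma d\sigma' .
\]
Here $b_N$ is bounded in $C^\infty$, $\ell_N=\ell(A_N^*)$ and $\tilde\ell_N=\tilde\ell(A_N^*)$. The function $Q_N$ vanishes to second order at $0$, and
\begin{equation}\label{QN}
NQ_N''=\sqrt{A_N^*}\begin{pmatrix}1&-1\\-1&1\end{pmatrix}+O\Big(\gamma+\frac{|\sigma|+|\sigma'|}T\Big),\qquad\partial^jQ_N=O(T^{1-|j|})\quad(|j|\ge2).
\end{equation}
As $A_N^*$ solves $\partial_AF(A,0,0)=2N\sqrt A$, we have $dA_N^*/dN\sim-1/T$. Both sequences $(\ell_N)$ and $(\tilde\ell_N)$ are therefore $c/T$-separated.

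\emph{Step 3: away from the turning points.} Consider a dyadic piece $I_N^\mu$ of $I_N$ on which $\max(|\sigma|,|\sigma'|)\sim\mu$, with $\mu_0\lesssim\mu\lesssim1$. By symmetry we assume $|\sigma|\sim\mu$. Note that $\mu\gg1/T$ and $\lambda\mu^3\ge1$.

If $|\ell_N|+|\tilde\ell_N|\ge C\mu^2$, two integrations by parts give $|I_N^\mu|\lesssim\mu^2\big(\lambda\mu(\mu^2+|\tilde\ell_N|)\big)^{-2}$. These terms sum to
\begin{equation}\label{ns}
O\big((1+T\mu^2)\mu^2(\lambda\mu^3)^{-1}\big)=O\big((\lambda\mu)^{-1}+T\mu/\lambda\big).
\end{equation}
There are $O(1+T\mu^2)$ other values of $N$. Those for which there is no critical point in $\sigma$ near the support also contribute \eqref{ns}.

For the remaining ones, the second derivative in $\sigma$ has size $\mu$. Stationary phase in $\sigma/\mu$ gives a factor $(\lambda\mu)^{-1/2}$ and an integral over $|\sigma'|\lesssim\mu$, whose amplitude has bounded variation. By \eqref{QN} its phase $\lambda\varphi$ satisfies
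\[
\varphi'=\tilde\ell_N-\sigma'^2+O(\mu/T),\qquad\varphi''=-2\sigma'+O(1/T),\qquad|\varphi'''|\ge1 .
\]
By Van der Corput's lemma this integral is $O(\lambda^{-1/3})$.

If $|\tilde\ell_N|\ge C/T$, which excludes $O(1)$ indices, the integral is also $O(\lambda^{-1/2}|\tilde\ell_N|^{-1/4})$. This is clear when $|\tilde\ell_N|\le\lambda^{-2/3}$. Otherwise we use $|\varphi'|\gtrsim|\tilde\ell_N|$ where $\sigma'^2\le|\tilde\ell_N|/2$, and $|\varphi''|\gtrsim|\tilde\ell_N|^{1/2}$ elsewhere. By separation, the sum of these $|\tilde\ell_N|^{-1/4}$ is $O(T\mu^{3/2})$. Hence
\[
\sum_N|I_N^\mu|\lesssim\lambda^{-5/6}\mu^{-1/2}+T\mu/\lambda .
\]
Summing over $\mu\gtrsim1/T$ gives $|S-S^{\rm turn}|\lesssim\lambda^{2/3}+(\lambda T)^{1/2}$.

\emph{Step 4: near the turning points.} The indices with $|\ell_N|+|\tilde\ell_N|\ge C\mu_0^2$ contribute \eqref{ns} with $\mu=\mu_0$, which is $O(T/\lambda)$. If $T\ge\lambda^{1/3}$, the other ones trivially contribute $O((1+T\mu_0^2)\mu_0^2)=O(T/\lambda)$. So $|S^{\rm turn}|\lesssim(\lambda T)^{1/2}$ in that case.

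If $T\le\lambda^{1/3}$, only $O(1)$ indices remain. Put $\sigma=(u+u')/N$, $\sigma'=(u-u')/N$ and $\Lambda=\lambda/N^3\gtrsim1$. By \eqref{QN}, on a fixed compact set the phase is $\Lambda$ times
\[
2u^2u'+\tfrac23u'^3+2\sqrt{A_N^*}\,u'^2+(\text{bounded linear terms})+O_{C^\infty}(\gamma+T^{-2}).
\]
In the variables $(N\sigma,N\sigma')$, the Hessian of this polynomial has a nonzero off-diagonal entry, so its rank is at least one. If $(\mathsf e,\mathsf e')$ spans its kernel, the third derivative in that direction is $2(\mathsf e^3-\mathsf e'^3)$. This vanishes only if $\mathsf e=\mathsf e'$, which forces $u=u'=0$. At a critical point located there, eliminating $u'$ leaves $-u^4/(2\sqrt{A_N^*})+O(u^5)$.

Near every degenerate critical point, we may thus apply stationary phase in one variable and Van der Corput's lemma of order three or four in the other. These conditions are stable under small perturbations. By compactness, $|I_N|\lesssim T^{-2}\Lambda^{-3/4}$ if $\gamma_0$ and $1/T_0$ are small. This gives $|S^{\rm turn}|\lesssim\lambda^{3/4}T^{-1/4}$.
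\end{proof}

\subsection{Proof of \eqref{goal} for $T\le\lambda^{1/3}$}
By Proposition \ref{point}, $K$ has size $\lambda^{3/4}T^{-1/4}$ at $(q,\infty)$ for every $q$.

Let $d=2$ and $\frac1q=\beta\delta$, with $\beta=\frac56$ or $\frac{11}{14}$. The pair $(q,r)$ lies between $(\infty,\infty)$, with weight $2\delta(1-\beta)$, and a pair $(q_0,r_0)$ with $\frac1{q_0}=\frac12-\frac1{r_0}<\frac12$. So $K$ has size
\[
(\lambda T)^{\beta/2}(\lambda^{3/4}T^{-1/4})^{1-\beta}=\lambda^{2/3}(T^3/\lambda)^{(3\beta-1)/12}\le\lambda^{2/3}.
\]

Let $d\ge3$, and suppose first that $T^{6d-11}\le\lambda$. We interpolate between $(2,\frac{2d}{d-2})$ and $(2,\infty)$. With $\nu=\frac1{3(d-2)}$, the size is
\[
(T^{n/2}\lambda^{1/2})^{1-\nu}(\lambda^{3/4}T^{-1/4})^\nu=\lambda^{2/3}\big(T^{2n(3d-7)-1}\lambda^{-(2d-5)}\big)^{\nu/4}.
\]
This is at most $\lambda^{2/3}$, because $(2d-5)(6d-11)-2n(3d-7)+1=2(d-3)(3d-7)\ge0$.

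Suppose now that $T^{6d-11}\ge\lambda$. By Lemma \ref{basic}(i), the norm of $K^{\rm turn}$ on $L^2L^2$ is $O(\tau/T)$, and that of $K-K^{\rm turn}$ is $O(\tau)$. We interpolate with $(2,\infty)$. Then $K-K^{\rm turn}$ has size $\lambda^{2/3}$. Since $\frac{1-2\delta}{2\delta}=\frac{3d-7}6$, the operator $K^{\rm turn}$ has size
\[
\lambda^{3/4}T^{-1/4}T^{-(3d-7)/6}=\lambda^{2/3}(\lambda/T^{6d-11})^{1/12}\le\lambda^{2/3}.
\]

\subsection{Proof of \eqref{goal} in case (c) for $T\ge\lambda^{1/3}$}
It is enough to show that $|S|\lesssim\lambda^{5/7}T^{1/7}$. For $T\le\lambda^{3/5}$ this follows from Proposition \ref{point}, so let $T\ge\lambda^{3/5}$.

In \eqref{Ssum}, the part of $\lambda F$ of order at least two in $(\sigma,\sigma')$ is $O_{C^\infty}(\lambda\gamma/T)=O_{C^\infty}(1)$, and we move it into the amplitude. The $k$-th term is then $e^{i\lambda F(A_k,0,0)}$ times a double Airy integral with arguments $\ell(A_k)$ and $\tilde\ell(A_k)$, defined in \eqref{ell}. For $b$ bounded in $C_0^\infty$ we have
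\begin{equation}\label{airy}
\Big|\int e^{i\lambda(\sigma^3/3-\sigma z)}b(\sigma)\,d\sigma\Big|\lesssim\lambda^{-1/3}\langle\lambda^{2/3}z\rangle^{-1/4},
\end{equation}
with rapid decay in $\lambda^{2/3}z$ for $z<0$. A Fourier series for $b$ gives the product bound for the double integral. Consequently, for $\mu\ge\lambda^{-2/3}$, the terms with $\min(\ell,\tilde\ell)\le\mu$ contribute $O(\lambda\mu^{1/2})$ to $S$. In particular $|S|\lesssim\lambda$, which suffices when $T\ge\lambda^2$.

For $T\le\lambda^2$, we discard the terms with $\min(\ell,\tilde\ell)\le C\max(T,\lambda)^{0}\max(T^{-2/3},\lambda^{-2/3})$, at a cost $O(\lambda T^{-1/3}+\lambda^{2/3})$. We split the others dyadically according to the smaller and the larger of $\ell,\tilde\ell$, of sizes $\mu\le\mu'$. Stationary phase in $\sigma,\sigma'$ turns each piece into at most four sums of length $O(\lambda\mu)$. Their coefficients have supremum and total variation $O((\mu\mu')^{-1/4})$, and their phases are
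\[
\lambda\big(F(A_k,0,0)\pm\tfrac23\ell^{3/2}\pm\tfrac23\tilde\ell^{3/2}\big).
\]
We have $F(A,0,0)=\mathrm{const}+\Theta A+O_{C^\infty}(\gamma T)$, $A_k=c(k/\lambda)^{2/3}+O_{C^\infty}(1/\lambda)$ as a function of $k/\lambda$, and $\mu^{-3/2}\ll T$. The third derivative in $k$ of these phases therefore has size $\epsilon_3=T/\lambda^2$.

By the third derivative test \cite[Theorem 5.11]{Ti}, such an exponential sum of length $m$ is $O(m\epsilon_3^{1/6}+m^{1/2}\epsilon_3^{-1/6})$. Partial summation, followed by summation in $\mu,\mu'$, gives
\[
|S|\lesssim\lambda T^{-1/3}+\lambda^{2/3}T^{1/6}+\lambda^{5/6}T^{-1/6}\log T\lesssim\lambda^{5/7}T^{1/7}\qquad\text{for }\lambda^{3/5}\le T\le\lambda^2 .
\]

\section{Large number of reflections: $T\ge\lambda^{1/3}$}\label{s4}

\begin{prop}\label{tubes}
If $T\ge\lambda^{1/3}$, then $K$ has size $\lambda^{2/3}$ at $(8,8)$.
\end{prop}

In cases (a) and (b) we have $q\le r\le8$. Interpolation with $(2,2)$ and H\"older's inequality then give \eqref{goal}, and this completes the proof of Proposition \ref{main}.

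Put $w=(h\tau)^{1/2}$ and $B=\max(1,(\lambda/T)^{1/2})$. Since $\gamma^3/w^2=\lambda\gamma/T\le\lambda/T^3$ and $(w\gamma/h)^2=\tau^2\lambda/T$, we have
\begin{equation}\label{scales}
\gamma^{3/2}\le w,\qquad w\gamma/h\le B .
\end{equation}

\subsection{A bilinear estimate}
Cut $\R^n_y$ into cubes of side $\tau$. Pairs of cubes at distance $\ge C\tau$ are harmless, by \eqref{far} and Young's inequality. We may thus restrict $y$ and $y'$ to a ball of radius $C\tau$, with centre $y_0$.

Cut also $I$ and $J$ into $O(T)$ intervals of length $c\sqrt\gamma$, with $c$ small, and fix two of them, $I_1\subset I$ and $I_2\subset J$. For $g_j$ supported in $t\in I_j$ and in our ball, set
\[
\mathcal E=\frac h\gamma\|g_1\|_{L^2}\|g_2\|_{L^2},\qquad\mathcal M=w^{-n}\gamma^{-1}\lambda\,\|g_1\|_{L^1}\|g_2\|_{L^1},
\]
the norms being taken in space-time. We shall prove
\begin{equation}\label{bil}
|\langle Kg_2,g_1\rangle|\lesssim\min\big(\mathcal M,\ \mathcal E^{4/15}\mathcal M^{11/15}\big).
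\end{equation}
This is a bound from $L^1$ to $L^\infty$, together with a restricted weak type bound from $L^{15/13}$ to $L^{15/2}$. By the Marcinkiewicz theorem, $1_{I_1}K1_{I_2}$ then maps $L^{8/7}$ to $L^8$ with norm $\lesssim(h/\gamma)^{1/4}(w^{-n}\gamma^{-1}\lambda)^{3/4}$. Summing over the $O(T^2)$ pairs $(I_1,I_2)$ costs a factor $T^{1/4}$. As $Th/\gamma=\tau/\lambda$, we obtain $\tau^{1/4}(w^{-n}\gamma^{-1}\lambda^{2/3})^{3/4}$, which is Proposition \ref{tubes}.

\subsection{Wave packets common to all the modes}
Fix $t_j\in I_j$. We subtract $\Phi_0(t_1,y_0,\theta,\alpha)$ from $\Phi$ and $\Phi_0$, which does not change $K$. The $\theta$ derivatives of $\Phi$, and their derivatives in $\alpha$, are now $O(\tau)$ on the supports of the $g_j$.

By \eqref{flat}, the equation $\nabla_\theta\Phi_0(t,y,\theta,\alpha)=Y$ defines a ray $y(t)$, with bounded speed. For $t\in I$, $t'\in J$ and $|y-y'|\lesssim\tau$, the Hessian in $\theta$ of $\Phi_0(t,y,\cdot)-\Phi_0(t',y',\cdot)$ is $2(t-t')\mathrm{Id}+O(\eps\tau)$. Hence, for each $\alpha$,
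\begin{equation}\label{diffeo}
(\theta,Y)\mapsto(y(t),y(t'))\ \text{ is a diffeomorphism onto its image, with Jacobian }\sim\tau^n .
\end{equation}

We label rays by their endpoints. A \emph{tube} is a pair $\TT=(y_1,y_2)$, and $(\theta_\TT(\alpha),Y_\TT(\alpha))$ are the parameters of the ray such that $y(t_j)=y_j$ for $j=1,2$. We only consider tubes with $|\theta_\TT(0)-\theta_0|\le3\eps$. All the $\alpha$ derivatives of $\theta_\TT$ are $O(1)$.

Let $y_\TT(t)$ be the ray corresponding to $\alpha=0$, and set
\[
\chi_\TT(Z)=\langle(y-y_\TT(t))/w\rangle^{-n-1},\qquad d\TT=w^{-2n}dy_1dy_2 .
\]
Using \eqref{diffeo} for $(t_1,t_2)$ and for $(t,t')$, we get
\begin{equation}\label{count}
\int\chi_\TT(Z)\chi_\TT(Z')\,d\TT\lesssim1\qquad\text{for }t\in I_1,\ t'\in I_2 .
\end{equation}

Fix $\chi\in C_0^\infty(\R^n)$ with $\|\chi\|_{L^2}=1$. The coherent states
\[
\Upsilon_{\theta_1,Y}(\theta)=(w/h)^{n/2}\chi(w(\theta-\theta_1)/h)\,e^{-iY\cdot\theta/h}
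\]
resolve the identity of $L^2(\R^n)$ for the measure $(2\pi h)^{-n}d\theta_1dY$. Those with $|\theta_1-\theta_0|\ge2\eps$ do not meet the support of $a$. In the $k$-th mode we change variables by $(\theta_1,Y)=(\theta_\TT(\alpha_k),Y_\TT(\alpha_k))$. The measure becomes $j(\TT,\alpha_k)^2d\TT$, where $j$ and its $\alpha$ derivatives are bounded.

Let $u_{\TT,k}$ be $j(\TT,\alpha_k)$ times the image by $\G_a$ of this state, placed in the $k$-th mode. Let $\mathsf F_\TT g=(\langle g,u_{\TT,k}\rangle)_k\in\ell^2$. For all $g,g'$ we have the identity
\begin{equation}\label{frame}
\langle\G_a^*g',\G_a^*g\rangle=\int\langle\mathsf F_\TT g',\mathsf F_\TT g\rangle_{\ell^2}\,d\TT .
\end{equation}

\begin{lemma}\label{tubek}
Let $K_\TT(Z,Z')=\sum_ku_{\TT,k}(Z)\overline{u_{\TT,k}(Z')}$, with $t,t'$ in the same interval $I_j$ and $y,y'$ in our ball. Then
\[
|K_\TT(Z,Z')|\lesssim w^{-n}\gamma^{-1}\lambda\,\chi_\TT(Z)\chi_\TT(Z').
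\]
If moreover $|t-t'|\ge mh/\gamma$ with $m\ge B^{1.01}$, this bound holds with an extra factor $m^{-1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the packets.} Write $\theta=\theta_\TT(\alpha)+(h/w)\vartheta$. Since $(h/w)^2\tau=h$, the part of the phase of $u_{\TT,k}$ which depends on $\vartheta$ is $\vartheta\cdot\mathcal D/w+O_{C^\infty}(1)$. Here
\[
\mathcal D=\mathcal D_0+O_{C^\infty}(\gamma^{3/2}),\qquad\mathcal D_0(t,y,\alpha)=\nabla_\theta\Phi_0(t,y,\theta_\TT(\alpha),\alpha)-Y_\TT(\alpha),
\]
and derivatives are taken in $(\vartheta,A,\sigma)$.

The key point is that $\mathcal D_0(t_j,y_j,\alpha)=0$ for every $\alpha$. The $\alpha$ derivatives of $\mathcal D_0$ are therefore
\[
O(|t-t_j|+|y-y_j|)=O(\sqrt\gamma+|y-y_\TT(t)|).
\]
Also $|\mathcal D_0(t,y,0)|\sim|y-y_\TT(t)|$. By \eqref{scales}, it follows that $|\mathcal D|\ge c|y-y_\TT(t)|-Cw$, and that the $(A,\sigma)$ derivatives of $\mathcal D$ are $O(w+|y-y_\TT(t)|)$. Integrating by parts in $\vartheta$, we obtain, up to a constant of modulus one,
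\[
u_{\TT,k}(Z)=w^{-n/2}\gamma^{-1/2}\lambda^{1/2}\int e^{i\Phi(Z,\theta_\TT(\alpha_k),\alpha_k,\sigma)/h}\,b(Z,A_k,\sigma)\,d\sigma,
\]
where $b$ and its $(A,\sigma)$ derivatives are $O(\langle(y-y_\TT(t))/w\rangle^{-M})$.

Let $z(A)=\gamma^{-1}\zeta(x,y,\theta_\TT(\alpha),\alpha)$, so that $\partial_Az=1+O_{C^\infty}(\gamma)$. By \eqref{airy},
\[
\sum_k|u_{\TT,k}(Z)|^2\lesssim w^{-n}\gamma^{-1}\lambda\,\langle(y-y_\TT(t))/w\rangle^{-M}.
\]
This proves the first bound. It also proves the second one when $|y-y_\TT(t)|+|y'-y_\TT(t')|\ge c'|t-t'|$, because $|t-t'|\ge mw/B\ge m^{1/101}w$ by \eqref{scales}.

\emph{Step 2: dispersion in a tube.} We may now assume $|y-y_\TT(t)|+|y'-y_\TT(t')|\le c'|t-t'|$, with $c'$ small. In particular $|y-y'|\lesssim|t-t'|$. Put $\rho=|t-t'|/\sqrt\gamma\le c$, so that $\lambda\rho\ge m$, and $\mathsf d=\rho+|X-X'|$. Define $z'$ like $z$, at the point $Z'$. The phase of $K_\TT$ is $\lambda$ times
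\[
\sigma^3/3-\sigma'^3/3-\sigma z(A)+\sigma'z'(A)+\Theta(A),\qquad\Theta=\gamma^{-3/2}\big[(t-t')E+\phi(x,y,\cdot)-\phi(x',y',\cdot)\big](\theta_\TT(\alpha),\alpha).
\]
By \eqref{flat}, the partial derivative in $\alpha$ of $\Phi_0(t,y,\cdot)-\Phi_0(t',y',\cdot)$ is $(t-t')(R_1^{2/3}+O(\eps))$. Its gradient in $\theta$ is $\mathcal D_0(t,y,\alpha)-\mathcal D_0(t',y',\alpha)=O((c'+\gamma)|t-t'|)$. Together with $\phi-\phi|_{x=0}=O(x^2)$, this gives
\begin{gather*}
\partial_A\Theta=\rho_*+O(\gamma\mathsf d)\ \text{ with }|\rho_*|\sim\rho,\qquad|z-z'|\ge c''|X-X'|-C\rho,\\
\partial_A^2\Theta,\ \partial_A(z-z'),\ \partial^2_A(z-z')=O(\gamma\mathsf d).
\end{gather*}

We apply \eqref{Poisson}. Since $|\sigma-\sigma'|\le1/10$ and $\rho$ is small, the terms with $N\ne0$ are nonstationary in $A$ and negligible. With $s=\sigma-\sigma'$, it remains to show that
\[
\lambda^2\Big|\iiint e^{i\lambda[s\sigma'^2+s^2\sigma'+s^3/3-sz-\sigma'(z-z')+\Theta]}\,b\,dA\,ds\,d\sigma'\Big|\lesssim\lambda(\lambda\rho)^{-1/2}
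\]
for $b$ bounded in $C_0^\infty$.

The Hessian in $(A,s)$ has determinant $-1+O(\gamma)$, so stationary phase in these variables gives a factor $\lambda^{-1}$. At the critical point, $s\,\partial_Az=\partial_A\Theta-\sigma'\partial_A(z-z')$. Hence $s=\rho_*+O(\gamma\mathsf d)$ and $ds/d\sigma'=O(\gamma\mathsf d)$. The reduced phase $\varphi(\sigma')$ satisfies
\[
\varphi'=2s\sigma'+s^2-(z-z'),\qquad\varphi''=2s+O(\gamma\mathsf d).
\]
If $|X-X'|\le C_1\rho$, then $|\varphi''|\gtrsim\rho$, and Van der Corput's lemma gives $(\lambda\rho)^{-1/2}$. Otherwise, for $C_1$ large, $|\varphi'|\gtrsim\mathsf d\gtrsim|\varphi''|$, and one integration by parts gives $(\lambda\rho)^{-1}$.
\end{proof}

\subsection{Proof of \eqref{bil}}
Let $g$ be $g_1$ or $g_2$. For $m=1,2,4,\dots$, cut the time axis into intervals $\iota$ of length $mh/\gamma$. Define
\[
\mathsf a_m(\TT)^2=\sum_\iota\|\mathsf F_\TT(1_\iota g)\|^2,\qquad\mathsf a^2=\sum_mm^{-1.02}\mathsf a_m^2,\qquad\mathsf b(\TT)=(w^{-n}\gamma^{-1}\lambda)^{1/2}\int|g|\chi_\TT\,dZ .
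\]
By \eqref{frame} and Lemma \ref{basic}(ii),
\[
\int\mathsf a_m^2\,d\TT=\sum_\iota\|\G_a^*(1_\iota g)\|^2\lesssim m\,\frac h\gamma\,\|g\|^2_{L^2}.
\]
Write $\mathsf a^{(j)},\mathsf b^{(j)}$ for the quantities attached to $g_j$. This bound and \eqref{count} give
\begin{equation}\label{ab}
\int\mathsf a^{(1)}\mathsf a^{(2)}\,d\TT\lesssim\mathcal E,\qquad\int\mathsf b^{(1)}\mathsf b^{(2)}\,d\TT\lesssim\mathcal M .
\end{equation}

The first bound of Lemma \ref{tubek} gives $\|\mathsf F_\TT g\|\lesssim\mathsf b$. Hence $|\langle Kg_2,g_1\rangle|\lesssim\mathcal M$, by \eqref{frame} and \eqref{ab}. When $B>1$, Proposition \ref{point} gives $|S|\lesssim\lambda/B$. So in all cases
\begin{equation}\label{MB}
|\langle Kg_2,g_1\rangle|\lesssim B^{-1}\mathcal M .
\end{equation}

Next we expand $\|\sum_\iota\mathsf F_\TT(1_\iota g)\|^2$. Equal or adjacent intervals contribute $O(\mathsf a_m^2)$. The other pairs are controlled by the second bound of Lemma \ref{tubek}. Thus
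\[
\|\mathsf F_\TT g\|\lesssim m^{0.51}\mathsf a+m^{-1/4}\mathsf b\qquad\text{for all dyadic }m\ge B^{1.01}.
\]
For each tube we take $m\sim\max((\mathsf b/\mathsf a)^{1/0.76},B^{1.01})$. With $\nu=25/76$, and recalling $\|\mathsf F_\TT g\|\lesssim\mathsf b$, we get
\[
\|\mathsf F_\TT g\|\lesssim\mathsf a^\nu\mathsf b^{1-\nu}+\min(B^{0.52}\mathsf a,\mathsf b).
\]
We multiply these bounds for $g_1$ and $g_2$. In the cross terms we bound the minimum by $B^{0.52\nu}\mathsf a^\nu\mathsf b^{1-\nu}$, and in the last term by $B^{0.52}\mathsf a$. Then \eqref{frame}, \eqref{ab} and H\"older's inequality yield
\[
|\langle Kg_2,g_1\rangle|\lesssim B^{0.52\nu}\mathcal E^\nu\mathcal M^{1-\nu}+B^{1.04}\mathcal E .
\]
Finally we take the geometric mean of each term with \eqref{MB}, with weights $\frac4{15\nu}=\frac{304}{375}$ and $\frac4{15}$ respectively. Both give $\mathcal E^{4/15}\mathcal M^{11/15}$ times a power of $B\ge1$. The exponents are $\frac{52}{375}-\frac{71}{375}$ and $\frac{4.16}{15}-\frac{11}{15}$, and both are negative. This proves \eqref{bil}.

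\section{Completion of the global linear estimates}\label{s5}

\subsection{Proof of the estimates in Theorems \ref{thm1} and \ref{thm2}}
It is enough to prove \eqref{Str} for the pairs (a), (b), (c) of Proposition \ref{main}. The other ones follow by interpolation with $(\infty,2)$ and from Bernstein's inequality for spectrally localized functions.

Let $v=\psi(P)v_h$ with $\|v_{h,0}\|_{L^2}=1$. Away from the gliding set we use the standard reduction (see \cite[Section 2.1]{Iv10b} or \cite[Appendix B]{IP}).
\begin{itemize}
\item In the interior, \eqref{free} applies to $\chi v$.
\item Near the boundary, the elliptic region contributes $O(h^\infty)$. This includes large tangential frequencies.
\item Near a hyperbolic point, $\LL$ is strictly hyperbolic with respect to $x$. Solving the Cauchy problem from $x=0$ with data $(0,\mathsf v)$ extends $Qv$ across the boundary, modulo $O(h^\infty)$, to a function $u$ with $u=O(1)$ and $\LL u=O(h)$ in $L^2H^d_h$. Again \eqref{free} applies.
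\end{itemize}
By compactness and Proposition \ref{rep}, it remains to bound $\chi(x,y)\G f$ for $x\ge0$. We split $f$ orthogonally into pieces $f^\gamma$ on which $\alpha_k/\gamma\in[2^{-1/2},2^{1/2})$, with $\gamma$ dyadic.

\emph{Remainders.} Call \emph{remainder} an operator
\[
f\mapsto h^{-n/2}\gamma^{-1/2}\sum_{\alpha_k\sim\gamma}\int e^{i\Phi_0(t,y,\theta,\alpha_k)/h}\,b_k(x,y,\theta)f_k(\theta)\,d\theta ,
\]
where $b_k$ has the support of an amplitude in $(y,\theta)$, and all its $(y,\theta)$ derivatives are $O(\lambda^{-M}\langle X\rangle^{-M})$. By \eqref{flat}, each of the $O(\lambda)$ terms is $O(\lambda^{-M})$ on $L^2$ at fixed time, and its $TT^*$ kernel is $O(\lambda^{-M}\gamma^{-1}(h|t-t'|)^{-n/2})$. As $n\delta<2/q$, Young's inequality bounds a remainder in $L^qL^r$ by
\[
\lambda^{-M}\gamma^{-\delta}h^{-n\delta/2}\lesssim\lambda^{-M}h^{-(n/2+2/3)\delta}\le\lambda^{-M}h^{-d\delta+1/q},
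\]
where we used \eqref{range}. This is summable in $\gamma$.

The factor $e^{i(\phi-\phi|_{x=0})/h}$ has derivatives bounded by powers of $\lambda\langle X\rangle$, so it can be absorbed in such a $b_k$. By the decay of $Ai$, the pieces with $\lambda$ bounded and the parts where $X\ge C$ are remainders. Elsewhere we write
\[
\A_0(h^{-2/3}\zeta)=\frac{\lambda^{1/3}}{2\pi}\int e^{i\lambda(\sigma^3/3-\sigma\zeta/\gamma)}d\sigma ,
\]
and similarly for $\A_0'$. The regions $|\sigma|\ge C$ and $\{|\sigma|\le\frac15,\ X\le c\}$ are nonstationary in $\sigma$ and give remainders.

Recall that $|\A_0'(\omega_k)|=(L'(\omega_k)/2\pi)^{1/2}$ is $\lambda^{1/6}$ times a smooth function of $A_k$; its sign is absorbed in $f_k$. What is left of $\chi\G f^\gamma$ is thus a bounded number of terms $u_\gamma=\G_af^\gamma$, in each of which $a$ is supported either in $X\sim1$ or in $|\sigma|\sim1$.

\emph{Summation in $\gamma$.} The terms of the first kind are supported in $x\sim\gamma$, so their supports have bounded overlap.

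For the second kind, $|\partial_x\Phi|\sim\sqrt\gamma$. Let $\Delta_\gamma$ be a smooth Fourier multiplier in $x$, supported in $|hD_x|\sim\sqrt\gamma$ and equal to one on a large enough such annulus. Nonstationary phase in $X$, with parameter $\lambda$, shows that $(1-\Delta_\gamma)\G_a$ is a remainder. To $\sum\Delta_\gamma u_\gamma$ we apply the Littlewood--Paley inequality in $x$.

In both cases, since $q\ge2$ and $2\le r<\infty$, Proposition \ref{main} gives, up to remainders,
\[
\Big\|\sum_\gamma u_\gamma\Big\|_{L^qL^r}\lesssim\Big(\sum_\gamma\|u_\gamma\|^2_{L^qL^r}\Big)^{1/2}\lesssim h^{-d\delta+1/q}\|f\| .
\]
This proves \eqref{Str}.

\subsection{Necessity of \eqref{range}}
We adapt the gallery mode example of \cite{Iv10a}. Choose $\theta_0$ with $\psi(|\theta_0|^2)\ne0$. Let $f_1=h^{-n/4}\chi((\theta-\theta_0)/\sqrt h)$, and $f_k=0$ for $k>1$. Let $y(t)$ solve $\nabla_\theta\Phi_0(t,y,\theta_0,\alpha_1)=0$. For $|t|\le c$, integrations by parts in $\theta$ give
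\[
|\G f|\lesssim h^{-n/4-1/3}\langle x/h^{2/3}\rangle^{-M}\langle(y-y(t))/\sqrt h\rangle^{-M},
\]
and $\|\G f(0)\|_{L^2(x>0)}\sim1$. After a cutoff, $\G f$ is therefore $O(h^\infty)$-close to a solution $v_h$ of \eqref{SE}, with $\|v_h\|_{L^2}\sim1$ and $\|(P-|\theta_0|^2)v_h\|_{L^2}\lesssim\sqrt h$.

For each $|t|\le c$, a fixed part of the mass of $\psi(P)v_h(t)$ lies in a set of measure $O(h^{n/2+2/3})$. By H\"older's inequality, $\|\psi(P)v_h\|_{L^qL^r}\gtrsim h^{-(n/2+2/3)\delta}$. So \eqref{Str} forces $(\frac n2+\frac23)\delta\le d\delta-\frac1q$, which is \eqref{range}.\qed

\begin{thebibliography}{99}
\bibitem{BSS} M. D. Blair, H. F. Smith and C. D. Sogge, \emph{Strichartz estimates and the nonlinear Schr\"odinger equation on manifolds with boundary}, Math. Ann. 354 (2012).
\bibitem{Bo} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. 1 (1991).
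\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.
\bibitem{In} A. E. Ingham, \emph{Some trigonometrical inequalities with applications to the theory of series}, Math. Z. 41 (1936).
\bibitem{Iv10a} O. Ivanovici, \emph{Counterexamples to Strichartz estimates for the wave equation in domains}, Math. Ann. 347 (2010).
\bibitem{Iv10b} O. Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles}, Anal. PDE 3 (2010).
\bibitem{Iv23} O. Ivanovici, \emph{Dispersive estimates for the Schr\"odinger equation in a strictly convex domain and applications}, arXiv:2009.13810.
\bibitem{Iv25} O. Ivanovici, \emph{Strichartz and dispersive estimates for quantum bouncing ball model: exponential sums and Van der Corput methods in 1D semi-classical Schr\"odinger equations}, arXiv:2510.01779.
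\bibitem{ILLP} O. Ivanovici, R. Lascar, G. Lebeau and F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains II: the general case}, Ann. PDE 9 (2023).
\bibitem{ILP} O. Ivanovici, G. Lebeau and F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains I: the Friedlander model case}, Ann. of Math. 180 (2014).
\bibitem{IP} O. Ivanovici and F. Planchon, \emph{Dispersion for the Schr\"odinger equation inside strictly convex domains: the general case}, arXiv preprint, October 2026.
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{MT} R. B. Melrose and M. E. Taylor, \emph{Boundary problems for wave equations with grazing and gliding rays}, monograph.
\bibitem{Mo} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.
\bibitem{SS} H. F. Smith and C. D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. 198 (2007).
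\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.
\end{thebibliography}

\end{document}
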